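\documentclass[12pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{quest}[thm]{Question}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sm}{\setminus}
\newcommand{\sub}{\subseteq}
\newcommand{\lam}{\lambda}
\DeclareMathOperator{\mr}{minrk}

\title{Clique-free Graphs with Many Maximal Independent Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
He, Nie and Spiro constructed $n$-vertex $K_t$-free graphs with $n^{(t-2)k/(t-1)-o(1)}$ maximal independent sets (MIS's) of size $k\ge 2(t-1)$, and they conjectured that this exponent is optimal. We disprove the conjecture for all $t\ge3$ and $k>6(t-1)$. For triangle-free graphs we show that the maximum is $n^{k-k^{1/2+o(1)}}$, where $n$ is large in terms of $k$ and the $o(1)$ term tends to zero with $k$. For general $t$ and large $k$, the exponent $1/2$ is replaced by a quantity between $1/(2t^3)$ and $O(\log t/\sqrt t)$. One ingredient is an explicit triangle-free graph on $k$ vertices with minrank $k^{1/2+o(1)}$.
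\end{abstract}

\section{Introduction}

A \textit{maximal independent set}, or MIS, of a graph is an independent set in which every other vertex has a neighbor. Miller and Muller~\cite{MM60} and Moon and Moser~\cite{MM65} showed that an $n$-vertex graph has at most $3^{n/3}$ MIS's, and Hujter and Tuza~\cite{HT} lowered this to $2^{n/2}$ for triangle-free graphs. Nielsen~\cite{Nielsen} counted MIS's of a fixed size $k$. Here the maximum is asymptotic to $(n/k)^k$, and it is attained by $k$ disjoint cliques.

He, Nie and Spiro~\cite{HNS} asked what happens to Nielsen's bound when large cliques are forbidden. Let $m_t(n,k)$ be the largest number of MIS's of size $k$ in an $n$-vertex $K_t$-free graph. For $k\ge2(t-1)$, their main theorem and main conjecture read as follows.

\begin{thm}[\cite{HNS}]\label{thm:HNS}
For fixed $t\ge3$ and $k\ge2(t-1)$ we have $m_t(n,k)\ge n^{k-\frac{k}{t-1}-o(1)}$, and the $o(1)$ term can be replaced by a constant factor when $t=3$.
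\end{thm}

\begin{conj}[\cite{HNS}]\label{conj:HNS}
For fixed $t\ge3$ and $k\ge2(t-1)$ we have $m_t(n,k)=O(n^{k-\frac{k}{t-1}})$.
\end{conj}

They proved the conjecture for $(t,k)=(3,4)$. For larger $k$ their best upper bound for triangle-free graphs was $O(n^{k-2})$, and they separately conjectured that $m_3(n,k)=O(n^{k-3})$ for some $k>4$. We know of no later improvement to either bound.

We show that forbidding a triangle costs only about $\sqrt k$ in the exponent, rather than $k/2$, and that this cost is unavoidable.

\begin{thm}\label{thm:three}
There are absolute constants $c,C>0$ such that, if $k$ is sufficiently large and $n$ is sufficiently large in terms of $k$, then
\[
n^{\,k-\sqrt k\,\exp(C\sqrt{\log k\log\log k})}\le m_3(n,k)\le n^{\,k-c\sqrt{k/\log k}}.
\]
\end{thm}

The upper bound proves the second conjecture above. The lower bound applies to every $t$, since $m_t(n,k)\ge m_3(n,k)$. When $t$ is large we can do better, and the cost is still a power of $k$.

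\begin{thm}\label{thm:general}
There is an absolute constant $C$ such that, if $t\ge3$, $k$ is sufficiently large in terms of $t$, and $n$ is sufficiently large in terms of $k$, then
\[
n^{\,k-k^{C\log t/\sqrt t}}\le m_t(n,k)\le n^{\,k-k^{1/(2t^3)}}.
\]
\end{thm}

We do not determine the correct power of $k$ for any $t\ge4$; see Question~\ref{quest:main}. Conjecture~\ref{conj:HNS} also fails for quite small $k$.

\begin{thm}\label{thm:small}
For fixed $t\ge3$ and $k>6(t-1)$ we have $m_t(n,k)\ge n^{k-\lceil\frac{k}{t-1}\rceil+1-o(1)}$. In particular, Conjecture~\ref{conj:HNS} is false for all such $t$ and $k$.
\end{thm}

All of our lower bounds come from a parameter of Haemers~\cite{Haemers}. A matrix $M$ \textit{fits} a graph $H$ if its diagonal entries are nonzero and $M_{ij}=0$ for all distinct non-adjacent $i,j$. The \textit{minrank} $\mr(H)$ is the least rank of a rational matrix that fits $H$.

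\begin{thm}\label{thm:transfer}
If $t\ge 3$ and $H$ is a fixed $K_t$-free graph on $k$ vertices, then for large $n$,
\[
m_t(n,k)\ge n^{k-\mr(H)}e^{-O(\sqrt{\log n})}.
\]
\end{thm}

The proof uses spheres in the manner of Behrend~\cite{Behrend} and of Gowers and Janzer~\cite{GJ}, whose result underlies Theorem~\ref{thm:HNS}. The graphs it produces are subgraphs of blowups of $H$. Hence Theorem~\ref{thm:small} also refutes the conjecture in~\cite{HNS} that subgraphs of blowups of $k$-vertex triangle-free graphs have $O(n^{k/2})$ MIS's of size $k$.

Triangle-free graphs of small minrank have been studied for other reasons. Cameron, Dang and Riis~\cite{CDR} used the Clebsch graph and its relatives to beat the analogous bound of $k/2$ for guessing games, and we borrow this example for Theorem~\ref{thm:small}; see~\cite{BSY,HX} for the related theory of storage codes. Codenotti, Pudl\'ak and Resta~\cite{CPR} found triangle-free graphs with minrank $O(k^{3/4})$, and the same exponent appears in recent work of Lu, Wu and Zhou~\cite{LWZ}. For Theorem~\ref{thm:three} we need the optimal exponent.

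\begin{thm}\label{thm:minrank}
For every large $k$ there is an explicit triangle-free graph $H$ on $k$ vertices with
\[
\mr(H)\le\sqrt k\,e^{O(\sqrt{\log k\log\log k})}.
\]
\end{thm}

The exponent $1/2$ cannot be lowered, because $\mr(H)\ge\alpha(H)\ge\lfloor\sqrt k\rfloor$ for triangle-free $H$. These graphs also give an explicit proof of the Ramsey bound $R(3,s)\ge s^{2-o(1)}$, whereas Alon's explicit construction~\cite{Alon} has exponent $3/2$.

Section~\ref{sec:constructions} contains all of the lower bounds. Section~\ref{sec:tools} develops a method for finding vertices with many common neighbors inside MIS's. We apply it to triangle-free graphs in Section~\ref{sec:three} and to general $t$ in Section~\ref{sec:general}. Section~\ref{sec:concluding} answers one more question from~\cite{HNS} and lists some open problems.

\medskip
{\bf Notation.} A $k$-MIS is an MIS of size $k$, and $u\sim v$ means that $u$ and $v$ are adjacent. Logarithms are natural unless a base is shown. We write $\mathbf 1[\cdot]$ for the indicator of a statement.

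\section{Constructions}\label{sec:constructions}

If $M$ fits $H$, then each coordinate of a vector in $\ker M$ is determined by the coordinates at its neighbors in $H$. A graph can only test two coordinates at a time, and we use inner products to express this dependence through such tests.

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Let $V(H)=[k]$, and let $M$ fit $H$ and have rank $r=\mr(H)$. Fix a basis $a^1,\dots,a^{k-r}\in\Z^k$ of $\ker M$ and an integer $K\ge1$ with $\sum_h|a^h_i|\le K$ for all $i$. Put
\[
D=\lceil\sqrt{\log n}\rceil,\qquad N=\lfloor (n/k)^{1/D}/(3K)\rfloor,\qquad Q=[-KN,KN]^D\cap\Z^D.
\]
For $z_1,\dots,z_{k-r}\in[N]^D$, set $x_i=\sum_h a_i^hz_h$. This gives $N^{D(k-r)}$ distinct tuples $(x_1,\dots,x_k)\in Q^k$, and each satisfies $\sum_jM_{ij}x_j=0$ for all $i$. Every $\langle x_i,x_j\rangle$ is an integer of absolute value at most $DK^2N^2$. Hence some matrix $(g_{ij})$ is the Gram matrix of at least
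\[
N^{D(k-r)}(3DK^2N^2)^{-k^2}\ge n^{k-r}e^{-O(\sqrt{\log n})}
\]
of these tuples. Call such tuples good.

Let $V_1,\dots,V_k$ be disjoint copies of the sets $\{y\in Q:\|y\|^2=g_{ii}\}$. Define $G$ on their union by joining $y\in V_i$ to $y'\in V_j$ when $ij\in E(H)$ and $\langle y,y'\rangle\ne g_{ij}$. Then $G$ is a subgraph of a blowup of $H$, so it is $K_t$-free, and it has at most $k(3KN)^D\le n$ vertices.

Each good tuple is an independent set of $G$. Suppose that $y\in V_i$ has no neighbor in it. Then $\langle y-x_i,x_j\rangle=0$ for every neighbor $j$ of $i$ in $H$. The $i$th row of $M$ expresses $x_i$ as a linear combination of these $x_j$, so $\langle y-x_i,x_i\rangle=0$. Thus $\|y\|^2=\|x_i\|^2+\|y-x_i\|^2$, which forces $y=x_i$. So every good tuple is a $k$-MIS.

To reach exactly $n$ vertices, add new vertices with neighborhood $V_1$. This creates no $K_t$, and the good tuples remain maximal.
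\end{proof}

We next describe the idea behind Theorem~\ref{thm:minrank}. Take a disjoint union of cliques, each labelled by binary strings, and split every clique into complete bipartite graphs according to where two strings first differ. Subtracting these pieces from the all-ones blocks leaves the identity matrix. To keep the rank small we merge pieces from different cliques, which creates new edges between the cliques. We arrange the merging so that convexity rules out triangles.

\begin{defn}\label{def:graph}
Let $b,D\ge1$, $B=2^b$ and $L=bD$. Split each string $x\in\{0,1\}^L$ into $D$ consecutive blocks of length $b$, and read each block as a digit in $\{0,\dots,B-1\}$. For $\ell\in[L]$ let $s(\ell)=\lfloor(\ell-1)/b\rfloor$. Let $p_\ell(x)\in\Z^D$ consist of the first $s(\ell)$ digits of $x$ followed by zeros, and let $r_\ell(x)$ be the string of bits of $x$ in positions $bs(\ell)+1,\dots,\ell-1$.

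The graph $H_{b,D}$ has vertex set $[LB]^D\times\{0,1\}^L$. The \textit{$\ell$th label} of a vertex is
\[
g_\ell(w,x)=\big(w+\ell\,p_\ell(x),\ \|p_\ell(x)\|^2,\ r_\ell(x)\big).
\]
Vertices $(w,x)$ and $(w',x')$ are adjacent if $w\ne w'$ and, for some $\ell$, they have the same $\ell$th label and $x_\ell\ne x'_\ell$. We call any such $\ell$ a \textit{color} of the edge.
\end{defn}

\begin{lem}\label{lem:rank}
We have $\mr(H_{b,D})\le3LDB^3(2LB)^D$.
\end{lem}
\begin{proof}
For $u=(w,x)$ and $v=(w',x')$, put
\[
M_{uv}=\mathbf 1[w=w']-\sum_{\ell=1}^L\mathbf 1[g_\ell(u)=g_\ell(v)]\cdot\mathbf 1[x_\ell\ne x'_\ell].
\]
If $w=w'$, then $g_\ell(u)=g_\ell(v)$ exactly when $x$ and $x'$ agree in their first $\ell-1$ bits. The sum is then $\mathbf 1[x\ne x']$, so $M_{uv}=\mathbf 1[u=v]$. If $w\ne w'$, then $M_{uv}=0$ unless $u\sim v$. Thus $M$ fits $H_{b,D}$.

The first term of $M$ has rank $(LB)^D$. The $\ell$th summand is a sum of two matrices of rank at most one for each value of $g_\ell$, and there are at most $(2LB)^D\cdot DB^2\cdot B$ such values. Adding these ranks gives the bound.
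\end{proof}

\begin{lem}\label{lem:trianglefree}
The graph $H_{b,D}$ is triangle-free.
\end{lem}
\begin{proof}
For a vertex $u=(w,x)$ we write $p_\ell(u)=p_\ell(x)$. Since the two ends of an edge have different $w$,
\begin{equation}\label{eq:distinct}
p_\ell(u)\ne p_\ell(v)\quad\text{whenever $uv$ is an edge of color $\ell$}.
\end{equation}
Suppose that $uv$, $vz$, $zu$ are edges with colors $\ell_1\le\ell_2\le\ell_3$, respectively. The edges of one color form a bipartite graph, so $\ell_1<\ell_3$. Adding the equations given by the first components of the labels, we get
\[
\ell_1\big(p_{\ell_1}(u)-p_{\ell_1}(v)\big)+\ell_2\big(p_{\ell_2}(v)-p_{\ell_2}(z)\big)+\ell_3\big(p_{\ell_3}(z)-p_{\ell_3}(u)\big)=0.
\]
Let $u^1,u^2,u^3$ be the vectors of digits of $u$ in the ranges $(0,s(\ell_1)]$, $(s(\ell_1),s(\ell_2)]$ and $(s(\ell_2),s(\ell_3)]$, and use the same notation for $v$ and $z$. On these three ranges the equation says that
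\begin{equation}\label{eq:convex}
(\ell_3-\ell_1)u^1=(\ell_2-\ell_1)v^1+(\ell_3-\ell_2)z^1,\qquad
\ell_3u^2=\ell_2v^2+(\ell_3-\ell_2)z^2,\qquad u^3=z^3.
\end{equation}
If $\ell_2=\ell_3$, then $u^1=v^1$, contrary to~\eqref{eq:distinct}. If $\ell_1=\ell_2$, then $u^1=z^1$ and the second range is empty, so $p_{\ell_3}(u)=p_{\ell_3}(z)$, again contrary to~\eqref{eq:distinct}. Hence $\ell_1<\ell_2<\ell_3$.

The second components of the labels, together with $u^3=z^3$, give $\|u^1\|=\|v^1\|$ and
\begin{equation}\label{eq:norms}
\|v^1\|^2+\|v^2\|^2=\|z^1\|^2+\|z^2\|^2=\|u^1\|^2+\|u^2\|^2.
\end{equation}
In particular $\|u^2\|=\|v^2\|$. By~\eqref{eq:convex}, for $i=1,2$ the vector $u^i$ is a convex combination of $v^i$ and $z^i$ with positive weights. Strict convexity of $\|\cdot\|^2$ now gives $\|z^i\|\ge\|u^i\|$, with equality only if $u^i=v^i=z^i$. By~\eqref{eq:norms} equality holds for both values of $i$. So $u^1=v^1$, contradicting~\eqref{eq:distinct}.
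\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:minrank}]
Take $b=\lceil\sqrt{\log k\log\log k}\rceil$ and $D=\lceil(\log_2k)/(2b)\rceil$. The graph $H_{b,D}$ has at least $B^{2D}\ge k$ vertices, and we let $H$ be the subgraph induced by the lexicographically first $k$ of them. Passing to an induced subgraph does not increase the minrank. We have $B^D\le B\sqrt k$ and $L=O(\log k)$, and both $B$ and $(2L)^D$ are $e^{O(\sqrt{\log k\log\log k})}$. The result follows from Lemmas~\ref{lem:rank} and~\ref{lem:trianglefree}.
\end{proof}

Theorems~\ref{thm:transfer} and~\ref{thm:minrank} give the lower bound in Theorem~\ref{thm:three}. The lower bound in Theorem~\ref{thm:general} follows in the same way from the next proposition.

\begin{prop}\label{prop:orth}
There is an absolute constant $C$ such that for all $t\ge3$ and $k\ge1$, some $K_t$-free graph on $k$ vertices has minrank at most $5t\,k^{C\log t/\sqrt t}$.
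\end{prop}

We use the random tensor products of Alon and Szegedy~\cite{AS}, whose result gives the exponent $O(\log\log t/\log t)$. As Haviv, Mattheus, Milojevi\'c and Wigderson~\cite{HMMW} did over finite fields, we combine them with a counting argument of Alon and R\"odl~\cite{AR}.

\begin{proof}
We may assume that $t\ge2000$, as otherwise the bound exceeds $k$ for large $C$. Let $g=\lfloor\sqrt{t/80}\rfloor\ge5$ and $d=400g^2\le 5t$. Let $\mu$ be the uniform measure on $\{\pm1\}^d$, and let $Q$ be the set of vectors with an even number of $-1$ entries.

\begin{claim}\label{cl:orth}
If $A,B\sub Q$ and $\mu(A),\mu(B)\ge e^{-g}$, then $A\times B$ contains at least $|A||B|/(40g)$ orthogonal pairs.
\end{claim}
\begin{proof}
A uniformly random orthogonal pair in $\{\pm1\}^d$ has the form $(x,xz)$, where $x$ is uniform, $z$ is an independent uniform vector with exactly $d/2$ entries $-1$, and the product is taken coordinatewise. It lies in $A\times B$ with probability
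\[
\pi=\sum_{S\sub[d]}\theta_{|S|}\,\widehat{1_A}(S)\,\widehat{1_B}(S),\qquad\text{where }\theta_{|S|}=\mathbb E\prod_{i\in S}z_i.
\]
The number $\binom dj\theta_j$ is the coefficient of $u^j$ in $(1-u^2)^{d/2}$. So $\theta_j=0$ for odd $j$, and
\[
|\theta_{2a}|=\prod_{i=1}^a\frac{2i-1}{d-2i+1}\le(4a/d)^a\qquad(1\le a\le d/4),
\]
with $|\theta_{2a}|$ decreasing in this range. Since $z\in Q$ and $A,B\sub Q$, the sets $S$ and $[d]\sm S$ contribute equally to $\pi$. Writing $W_j(A)=\sum_{|S|=j}\widehat{1_A}(S)^2$, we obtain
\[
\pi\ge2\mu(A)\mu(B)-2\sum_{a=1}^{d/4}|\theta_{2a}|\sqrt{W_{2a}(A)W_{2a}(B)}.
\]
The small-set expansion theorem~\cite[Chapter 9]{OD} states that $\sum_j\rho^jW_j(A)\le\mu(A)^{2/(1+\rho)}$ for $0\le\rho\le1$. For $a\le g$, the choice $\rho=a/g$ gives $W_{2a}(A)\le(eg/a)^{2a}\mu(A)^2$, and likewise for $B$. The terms with $a\le g$ therefore sum to at most $\sum_{a\ge1}(e^2/100)^a\mu(A)\mu(B)\le0.1\mu(A)\mu(B)$. By Cauchy--Schwarz and Parseval, the other terms sum to at most $(100g)^{-g}\sqrt{\mu(A)\mu(B)}\le0.1\mu(A)\mu(B)$. Thus $\pi\ge\mu(A)\mu(B)$. The claim follows, because $\{\pm1\}^d$ has $2^d\binom d{d/2}\ge4^d/(40g)$ ordered orthogonal pairs.
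\end{proof}

Let $x_1,\dots,x_t$ be independent and uniform in $Q$, and let $A_i$ be the set of vectors in $Q$ orthogonal to none of $x_1,\dots,x_{i-1}$. If $\mu(A_i)<e^{-g}$, put $B_i=A_i$. Otherwise let $B_i$ be the set of vectors in $Q$ orthogonal to fewer than $|A_i|/(40g)$ members of $A_i$. In both cases $\mu(B_i)<e^{-g}$, by Claim~\ref{cl:orth}.

Suppose that no two of the $x_i$ are orthogonal. Whenever $x_i\notin B_i$, we have $\mu(A_i)\ge e^{-g}$ and $|A_{i+1}|\le(1-\frac1{40g})|A_i|$. This happens at most $40g^2\le t/2$ times. As $B_i$ is determined by $x_1,\dots,x_{i-1}$, the probability that no two of the $x_i$ are orthogonal is at most $2^t(2e^{-g})^{t/2}\le e^{-gt/4}$.

Now let $h=\lceil4\log k/g\rceil$. Take $k$ independent vectors, each a tensor product of $h$ independent uniform members of $Q$, and join two of them if they are not orthogonal. Inner products multiply under tensor products, so the expected number of copies of $K_t$ is at most $\binom kte^{-hgt/4}<1$. The Gram matrix fits this graph and has rank at most $d^h\le d\,k^{4\log d/g}$.
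\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
The Clebsch graph is the Cayley graph of $\mathbb F_2^4$ with generators $e_1,e_2,e_3,e_4$ and $e_1+e_2+e_3+e_4$. It is triangle-free. A character of weight $w$ has eigenvalue $4-2w+(-1)^w$, which equals $1$ for the ten characters with $w\in\{1,2\}$. So its adjacency matrix minus the identity has rank $6$.

Replace each vertex by a clique of size $a=\lfloor(t-1)/2\rfloor$. Repeating rows and columns shows that the new graph is fitted by a product $PR$, where $P$ has six columns and $R$ has six rows. If $t-1=2a+1$, also add six pairwise non-adjacent vertices joined to all the old ones, and use the matrix $\binom PI(R\ \ I)$. In both cases we get a $K_t$-free graph of minrank at most $6$ with $6(t-1)+4a\ge7(t-1)$ vertices.

Let $q=\lceil k/(t-1)\rceil-1\ge6$, and add $q-6$ disjoint copies of $K_{t-1}$, each of which has minrank $1$. The result has minrank at most $q$ and at least $(q+1)(t-1)\ge k$ vertices. Apply Theorem~\ref{thm:transfer} to an induced subgraph on $k$ vertices, and note that $q<k/(t-1)$.
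\end{proof}

\section{Finding common neighbors}\label{sec:tools}

In the next three sections $t\ge3$, $k$ and $f>0$ are fixed, and we suppose that for infinitely many $n$ there is an $n$-vertex $K_t$-free graph $G$ with at least $n^{k-f}$ MIS's of size $k$. Asymptotic notation refers to $n\to\infty$ along this sequence, with all other parameters fixed.

By taking a random partition $V(G)=V_1\cup\dots\cup V_k$, we find a family $\F$ of $\Omega(n^{k-f})$ MIS's $X$, each with exactly one vertex $X_i$ in every $V_i$. The parts need not be independent. For $A\sub[k]$ and $\G\sub\F$ we write
\[
X_A=\{X_i:i\in A\},\qquad d_\G(X,A)=|\{Y\in\G:Y_A=X_A\}|.
\]

\begin{defn}
A set of vertices is \textit{$(s,\gamma)$-rich} if its common neighborhood contains at least $n^{s-\gamma}$ ordered copies of $K_s$. Every set is $(0,0)$-rich.
\end{defn}

Our contradictions will come from the following application of dependent random choice (see~\cite{FS}).

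\begin{lem}\label{lem:end}
Let $S\sub[k]$ with $|S|\ge2$. If $X_P$ is $(t-2,\gamma)$-rich for all $X\in\F$ and all pairs $P\sub S$, then $|S|\le f+\gamma\binom{|S|}2$.
\end{lem}
\begin{proof}
For each pair $P\sub S$, choose $K_P\in V(G)^{t-2}$ uniformly and independently. Let $\G$ consist of those $X\in\F$ such that, for every $P$, the tuple $K_P$ is a clique in the common neighborhood of $X_P$. For some choice we have $|\G|\ge n^{-\gamma\binom{|S|}2}|\F|$.

The common neighborhood of a $K_{t-2}$ is independent. So if $X,Y\in\G$ agree outside $S$, then $X\cup Y$ is independent, and maximality gives $X=Y$. Hence $|\G|\le n^{k-|S|}$, and we compare exponents.
\end{proof}

To produce rich sets, we first enlarge each set of coordinates until the remaining coordinates are well spread. Choosing a maximal restriction in this way is a standard device; see for example~\cite{GPW}.

\begin{lem}\label{lem:closure}
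Let $0<\lam<1$. There are a family $\F^*\sub\F$ with $|\F^*|=\Omega(|\F|)$ and, for each $A\sub[k]$, a set $\bar A$ with $A\sub\bar A\sub[k]$ and $|\bar A\sm A|\le f/\lam$, such that
\begin{equation}\label{eq:spread}
d_\F(X,B)\le n^{-(1-\lam)|B\sm\bar A|}\,d_\F(X,\bar A)\qquad\text{for all }X\in\F^*\text{ and }B\supseteq\bar A.
\end{equation}
\end{lem}
\begin{proof}
At least half of the members $X\in\F$ satisfy $d_\F(X,A)\ge2^{-k-1}n^{-|A|}|\F|$ for every $A$. For each such $X$ and each $A$, let $\bar A$ be a set $B\supseteq A$ that maximizes $d_\F(X,B)n^{(1-\lam)|B|}$. Then~\eqref{eq:spread} holds for $X$, and
\[
n^{k-\lam|\bar A|}\ge d_\F(X,\bar A)n^{(1-\lam)|\bar A|}\ge d_\F(X,A)n^{(1-\lam)|A|}=\Omega(n^{k-f-\lam|A|}).
\]
Since $|\bar A\sm A|$ is an integer, it is at most $f/\lam$ for large $n$. Finally, the map $A\mapsto\bar A$ is the same for a constant fraction of these $X$, and they form $\F^*$.
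\end{proof}

Fix $\lam$, $\F^*$ and the sets $\bar A$ for the rest of this section. Summing~\eqref{eq:spread} over the possible values of $X_{\bar A}$ shows that
\begin{equation}\label{eq:vertex}
|\{X\in\F^*:X_j=w\}|\le n^{\lam-1}|\F|\qquad\text{for all }j\notin\bar A\text{ and }w\in V_j.
\end{equation}

The next lemma uses maximality to find many neighbors of $X_j$, each lying in an MIS that shares $X_{\bar A}$ with $X$.

\begin{lem}\label{lem:step}
Let $j\notin\bar A$ and $J\sub[k]\sm\{j\}$. Let $\G\sub\F^*$ satisfy $|\G|=\Omega(n^{-\varepsilon}|\F|)$, where $\varepsilon+\lam(|J|+1)<1$. Then there are $\Omega(n^{1-\lam}|\G|)$ pairs $(X,y)$ such that $X\in\G$, $y\sim X_j$, and $y=Y_i$ for some $i\notin\bar A\cup J\cup\{j\}$ and some $Y\in\G$ with $Y_{\bar A}=X_{\bar A}$.
\end{lem}
\begin{proof}
We may assume that $J\cap\bar A=\emptyset$. Each value of $X_{\bar A}$ extends to at most $n^{|J|}$ values of $X_{\bar A\cup J}$. So at least half of the members $X\in\G$ satisfy
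\begin{equation}\label{eq:typical}
d_\G(X,\bar A\cup J)\ge\frac{|\G|}{2|\F|}\,n^{-|J|}\,d_\F(X,\bar A).
\end{equation}
For each of them, choose $B$ with $\bar A\cup J\sub B\sub[k]\sm\{j\}$ to maximize $d_\G(X,B)n^{(1-\lam)|B|}$. One set $B$ is chosen by a family $\G'$ of size at least $2^{-k-1}|\G|$. For $X\in\G'$, the choice of $B$ gives
\begin{equation}\label{eq:i}
d_\G(X,B\cup\{i\})\le n^{\lam-1}d_\G(X,B)\qquad\text{for all }i\notin B\cup\{j\}.
\end{equation}
Put $\beta=|B\sm\bar A|$. The choice of $B$ and~\eqref{eq:typical} also give
\[
d_\G(X,B)\ge n^{-(1-\lam)(\beta-|J|)}d_\G(X,\bar A\cup J)=\Omega\big(n^{-(1-\lam)\beta-\lam|J|-\varepsilon}\,d_\F(X,\bar A)\big).
\]
On the other hand, $d_\G(X,B\cup\{j\})\le n^{-(1-\lam)(\beta+1)}d_\F(X,\bar A)$ by~\eqref{eq:spread}. Our assumption on $\varepsilon$ therefore implies
\begin{equation}\label{eq:j}
d_\G(X,B\cup\{j\})=o(d_\G(X,B)).
\end{equation}

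Partition $\G'$ into classes according to $X_B$. Keep the classes $\cL$ with $|\cL|\ge2^{-k-2}d_\G(X,B)$ for $X\in\cL$. The others contain at most $2^{-k-2}|\G|$ members in total, so the kept classes contain $\Omega(|\G|)$ members.

Consider a kept class $\cL$. Joining $X,Y\in\cL$ when $X_j\sim Y_j$ defines a $K_t$-free graph. By Tur\'an's theorem, at least $|\cL|^2/(t-1)$ ordered pairs $(X,Y)$ have $X_j\not\sim Y_j$. By~\eqref{eq:j}, only $o(|\cL|^2)$ of them have $X_j=Y_j$. For each remaining pair, the maximality of $Y$ gives $X_j\sim Y_i$ for some $i\ne j$, and $i\notin B$ because $Y_B=X_B$. By~\eqref{eq:i}, each resulting pair $(X,Y_i)$ arises from $O(n^{\lam-1}|\cL|)$ choices of $Y$. Thus $\cL$ supplies $\Omega(n^{1-\lam}|\cL|)$ distinct pairs, and we sum over the kept classes.
\end{proof}

We now iterate Lemma~\ref{lem:step}. We cannot control the parts in which the neighbors are found, so we record which sets of neighbors are guaranteed to lie in a common MIS.

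\begin{defn}
Given sets $A_r\sub[k]$ and indices $i_r\in[k]$, a set $R$ of subscripts is \textit{linked} if $i_{r'}\in A_r$ for all $r<r'$ in $R$. We write $P_R=\{i_r:r\in R\}$.
\end{defn}

\begin{lem}\label{lem:main}
Let $0\le s\le t-3$, $p=t-s-1$, $0\le\gamma\le\lam$ and $4\ell\lam\le1$. Let $A_1,\dots,A_\ell\sub[k]$, and suppose that $j\notin\bar A_r$ for all $r$. Let $\cP$ be a family of $p$-subsets of $[k]\sm\{j\}$ with $\gamma|\cP|\le1/2$, such that $X_{P\cup\{j\}}$ is $(s,\gamma)$-rich for all $X\in\F$ and $P\in\cP$.

Then there are distinct indices $i_r\notin A_r\cup\{j\}$, for $r\in[\ell]$, with the following property: if $R\sub[\ell]$ is linked and $P_R\in\cP$, then $Y_{P_R}$ is $(s+1,2t\lam)$-rich for some $Y\in\F$.
\end{lem}
\begin{proof}
Let $\cE\sub V(G)^t$ be the set of sequences $(w,K,y_1,\dots,y_p)$ such that $(w,K)$ is an ordered $K_{s+1}$ in the common neighborhood of $\{y_1,\dots,y_p\}$, and $\{y_1,\dots,y_p\}$ is not $(s+1,2t\lam)$-rich. Then $|\cE|<n^{p+s+1-2t\lam}=n^{t(1-2\lam)}$.

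Call a sequence of $a\le t$ vertices \textit{safe} if it is an initial segment of fewer than $n^{(t-a)(1-2\lam)}$ members of $\cE$. The empty sequence is safe, and no safe sequence of length $t$ lies in $\cE$. Moreover, a safe sequence has fewer than $n^{b(1-2\lam)}$ unsafe extensions by $b$ further vertices.

In particular, fewer than $n^{1-2\lam}$ single vertices are unsafe. By~\eqref{eq:vertex}, the vertex $X_j$ is safe for all but $o(|\F|)$ members $X\in\F^*$. For such an $X$ and any $P\in\cP$, the common neighborhood of $X_{P\cup\{j\}}$ contains at least $n^{s-\gamma}/2$ ordered copies $K$ of $K_s$ for which $(X_j,K)$ is safe. This is trivial for $s=0$, and for $s\ge1$ it holds because $\gamma<2\lam s$.

Choose tuples $K_P\in V(G)^s$ uniformly and independently for $P\in\cP$. By averaging, we can fix these tuples and a family $\G_0\sub\F^*$ with $|\G_0|=\Omega(n^{-1/2}|\F|)$ such that, for all $X\in\G_0$ and $P\in\cP$,
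\begin{equation}\label{eq:KP}
K_P\text{ is a clique in the common neighborhood of }X_{P\cup\{j\}},\text{ and }(X_j,K_P)\text{ is safe}.
\end{equation}

We construct families $\G_0\supseteq\G_1\supseteq\dots\supseteq\G_\ell$ with $|\G_r|=\Omega(n^{-1/2-r\lam}|\F|)$, distinct indices $i_r\notin A_r\cup\{j\}$, and vertices $y_r\in V_{i_r}$, so that every $X\in\G_r$ satisfies:
\begin{enumerate}
\item[(a)] $X_j\sim y_r$;
\item[(b)] some $Y\in\G_{r-1}$ has $Y_{i_r}=y_r$ and $Y_{A_r}=X_{A_r}$;
\item[(c)] $(X_j,K_P,y_{r_1},\dots,y_{r_a})$ is safe for all $P\in\cP$, $a\le p$ and $r_1<\dots<r_a\le r$.
\end{enumerate}
At step $r$, apply Lemma~\ref{lem:step} to $\G_{r-1}$ with $A=A_r$ and $J=\{i_1,\dots,i_{r-1}\}$. This is allowed because $1/2+(2r-1)\lam<1$. We obtain $\Omega(n^{1-\lam}|\G_{r-1}|)$ pairs $(X,y)$ for which $y_r=y$ would satisfy (a) and (b), with $y$ in a permitted part. For each $X$, only $O(n^{1-2\lam})$ vertices $y$ would violate (c), since $y$ is being appended to a bounded number of safe sequences. After deleting those pairs, some vertex $y_r$ lies in $\Omega(n^{-\lam}|\G_{r-1}|)$ of the remaining pairs. Their first entries form $\G_r$.

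Now let $R=\{r_1<\dots<r_p\}$ be linked, with $P=P_R\in\cP$. We claim that for each $a\in[p]$, some member of $\G_{r_a-1}$ contains $y_{r_a},\dots,y_{r_p}$. For $a=p$ this follows from (b). If $X\in\G_{r_{a+1}-1}\sub\G_{r_a}$ contains $y_{r_{a+1}},\dots,y_{r_p}$, then these vertices lie in $X_{A_{r_a}}$ because $R$ is linked. So the set $Y$ given by (b) contains them as well as $y_{r_a}$, which proves the claim by downward induction.

Thus some $Y\in\G_0$ has $Y_P=\{y_{r_1},\dots,y_{r_p}\}$. Take any $X\in\G_\ell$. By (a), and by~\eqref{eq:KP} applied to both $X$ and $Y$, the tuple $(X_j,K_P)$ is a clique in the common neighborhood of $Y_P$. By (c), the sequence $(X_j,K_P,y_{r_1},\dots,y_{r_p})$ is not in $\cE$. Hence $Y_P$ is $(s+1,2t\lam)$-rich.
\end{proof}

\section{The case $t=3$}\label{sec:three}

The upper bound in Theorem~\ref{thm:three} follows from the next proposition, with $h$ taken as large as possible. The case $h=6$ gives $m_3(n,k)=O(n^{k-3})$ for all $k\ge25000$.

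\begin{prop}\label{prop:three}
If $h\ge2$ is an integer and $k\ge32h^2(\log_2k+6)$, then $m_3(n,k)<n^{k-h/2}$ for all sufficiently large $n$.
\end{prop}
\begin{proof}
Suppose not, and take $\F$ as in Section~\ref{sec:tools} with $t=3$ and $f=h/2$. Put
\[
\lam=2h/k,\qquad\ell=4h(\lceil\log_2k\rceil+5),
\]
so that $4\ell\lam\le1$ and $f/\lam=k/4$. Let $\Gamma$ be the graph on $[k]$ whose edges are the pairs $P$ for which $X_P$ is not $(1,6\lam)$-rich. By passing to a constant fraction of $\F$, we may assume that $\Gamma$ is the same for every $X\in\F$.

Since $h/2+6\lam\binom h2<h$, Lemma~\ref{lem:end} shows that $\Gamma$ has no independent set of size $h$. By Tur\'an's theorem, any $\ell$ vertices of $\Gamma$ span at least $\ell^2/(4h)$ edges.

\begin{claim}\label{cl:random}
There are sets $A_1,\dots,A_{4\ell}\sub[k]$ with $\sum_r|A_r|\le2\ell k$ and the following property. For every $\ell$-set $I\sub[4\ell]$ and every choice of distinct indices $(i_r)_{r\in I}$, some linked pair $R\sub I$ has $P_R\in E(\Gamma)$.
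\end{claim}
\begin{proof}
Choose the sets uniformly and independently. By symmetry, the bound on their sizes holds with probability at least $1/2$. For fixed $I$ and $(i_r)$, the pairs $R\sub I$ are linked independently, each with probability $1/2$. So the second property fails with probability at most $2^{4\ell}k^\ell2^{-\ell^2/(4h)}\le2^{-\ell}<1/2$.
\end{proof}

Apply Lemma~\ref{lem:closure}. Then $\sum_r|\bar A_r|\le3\ell k$, so there are $j\in[k]$ and an $\ell$-set $I$ with $j\notin\bar A_r$ for all $r\in I$. Apply Lemma~\ref{lem:main} to the sets $(A_r)_{r\in I}$, with $s=\gamma=0$ and with $\cP$ consisting of all pairs that avoid $j$. It gives distinct indices $(i_r)_{r\in I}$ such that $P_R\notin E(\Gamma)$ for every linked pair $R$. This contradicts Claim~\ref{cl:random}.
\end{proof}

\section{The case $t\ge4$}\label{sec:general}

For larger $t$ we apply Lemma~\ref{lem:main} repeatedly, gaining one clique vertex each time. The condition $\gamma|\cP|\le1/2$ prevents us from putting all available $p$-sets into $\cP$, so we use a sparse random sample of them.

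We need Janson's inequality~\cite[Chapter 8]{AlonSpencer}. Suppose that each of a collection of events asserts that certain independent Bernoulli variables all equal $1$. Let $\mu$ be the sum of their probabilities, and let $\Delta$ be the sum of $\Pr(E\cap E')$ over ordered pairs of distinct events that share a variable. Then the probability that none of the events occurs is at most $e^{-\mu+\Delta/2}$.

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:general}]
The argument works for every $t\ge3$. Suppose that the bound fails for infinitely many $n$, and take $\F$ as in Section~\ref{sec:tools} with $f=\lceil k^{1/(2t^3)}\rceil$. Let $F=32f$, which we may assume is large in terms of $t$. For $0\le s\le t-2$, put
\[
N_s=F^{2t^2(t-1-s)},\qquad\eta_s=F^{-t(t-1-s)},\qquad\lam_s=\frac F{4N_s}.
\]
Let $\gamma_0=0$ and $\gamma_{s+1}=2t\lam_s$. For large $k$ we have $N_0\le k\le F^{2t^3}$.

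Call a $(t-s)$-set $P\sub[k]$ \textit{$s$-bad} if $X_P$ is not $(s,\gamma_s)$-rich. By passing to a constant fraction of $\F$, we may assume that this does not depend on $X\in\F$, for any $s$ and $P$.

\begin{claim}\label{cl:levels}
For each $0\le s\le t-2$ there is a set $S\sub[k]$ of size $N_s$ such that at most an $\eta_s$ fraction of its $(t-s)$-subsets are $s$-bad.
\end{claim}
\begin{proof}
No set is $0$-bad, so the case $s=0$ is clear. Suppose that $S$ is such a set for some $s\le t-3$, and write
\[
N=N_s,\qquad p=t-s-1,\qquad\ell=N/F,\qquad\eta=\eta_{s+1},\qquad q=\frac F{\eta\,\ell^{p-1}}.
\]
Note that $4\ell\lam_s=1$, $f/\lam_s=N/8$ and $q\ell^{p-2}\le1/F$. Let $T_1,\dots,T_{8\ell}$ be independent uniformly random subsets of $S$, and set $A_r=[k]\sm T_r$. Let $\cQ$ contain each $p$-subset of $S$ independently with probability $q$.

Consider a choice of $j\in S$, an $\ell$-set $I\sub[8\ell]$, and distinct indices $(i_r)_{r\in I}$ in $S\sm\{j\}$. Call a $p$-set $R\sub I$ a \textit{witness} if $P_R$ is $(s+1)$-bad and $P_R\cup\{j\}$ is not $s$-bad. Suppose that there are $W\ge\frac\eta2\binom\ell p$ witnesses. We apply Janson's inequality to the events that a given witness $R$ is linked and has $P_R\in\cQ$. Two of these events share a variable only if the witnesses share a pair. Hence, for some $c_t>0$,
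\[
\mu=Wq2^{-\binom p2}\ge c_tF\ell,\qquad\Delta\le W\binom p2\ell^{p-2}q^2\le\mu.
\]
So none of the events occurs with probability at most $e^{-c_tF\ell/2}$. There are at most $2^{8\ell}k^{\ell+1}$ choices of $j$, $I$ and $(i_r)$, and $\log k\le2t^3\log F$. Thus the following holds with probability at least $7/8$:
\begin{enumerate}
\item[($*$)] for every choice with at least $\frac\eta2\binom\ell p$ witnesses, some witness $R$ is linked and has $P_R\in\cQ$.
\end{enumerate}
With probability at least $3/4$ we have $|\cQ|\le4qN^p=4F^pN/\eta$, and with probability at least $1/2$ we have $\sum_r|T_r|\ge4\ell N$. Fix an outcome with all three properties.

Apply Lemma~\ref{lem:closure} with $\lam=\lam_s$. Then $\sum_r|S\sm\bar A_r|\ge3\ell N$, so at least $N/4$ elements of $S$ lie outside at least $\ell$ of the sets $\bar A_r$. Fewer than $N/4$ elements lie in more than $4\eta_s\binom{N-1}p$ of the $s$-bad subsets of $S$. We can therefore choose $j\in S$ that lies in at most $4\eta_s\binom{N-1}p$ such subsets, together with an $\ell$-set $I$ such that $j\notin\bar A_r$ for all $r\in I$.

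Let $\cP$ consist of those $P\in\cQ$ for which $j\notin P$ and $P\cup\{j\}$ is not $s$-bad. If $s\ge1$, then $\gamma_s=2tF^{-2t^2}\lam_s\le\lam_s$ and
\[
\gamma_s|\cP|\le2tF^{p+1-2t^2}/\eta\le2tF^{t-t^2}\le1/2.
\]
If $s=0$, then $\gamma_s=0$. So Lemma~\ref{lem:main} applies to $(A_r)_{r\in I}$ with $\gamma=\gamma_s$. It gives distinct indices $i_r\in S\sm\{j\}$ for which no linked witness $R$ has $P_R\in\cQ$. By ($*$), there are fewer than $\frac\eta2\binom\ell p$ witnesses. Also, the number of $p$-sets $R\sub I$ for which $P_R\cup\{j\}$ is $s$-bad is at most
\[
4\eta_s\binom{N-1}p\le4\eta F^{-t}(2F)^p\binom\ell p\le\frac\eta2\binom\ell p.
\]
Hence at most an $\eta$ fraction of the $p$-subsets of $\{i_r:r\in I\}$ are $(s+1)$-bad. Since $\ell\ge N_{s+1}$, averaging gives a subset of size $N_{s+1}$ with the same property.
\end{proof}

Take $s=t-2$ in Claim~\ref{cl:levels}. At most an $F^{-t}$ fraction of the pairs in $S$ are $(t-2)$-bad, so some $F$-subset of $S$ contains no such pair. Lemma~\ref{lem:end} now gives $F\le f+\gamma_{t-2}F^2\le f+1$, which is false because $F=32f$.
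\end{proof}

\section{Concluding Remarks}\label{sec:concluding}

He, Nie and Spiro also asked whether the $o(1)$ loss in their bound $m_4(n,3)\ge n^{2-o(1)}$ is necessary, and they showed that it is for tripartite graphs. Iterating their argument settles the general case.

\begin{prop}
For every fixed $t\ge3$ we have $m_t(n,3)=o(n^2)$.
\end{prop}
\begin{proof}
Otherwise there is a family $\F$ as in Section~\ref{sec:tools} with $k=3$ and $|\F|=\Omega(n^2)$. The vertices that complete a given pair to a $3$-MIS form a clique. So after passing to a constant fraction of $\F$, we may assume that any two members share at most one vertex.

Discard the members $X$ for which $X_3$ lies in fewer than $|\F|/(2n)$ members. The pairs covered by the remaining members form a graph $G'$ with $\Omega(n^2)$ edge-disjoint triangles. By the triangle removal lemma~\cite{RS}, $G'$ has $\Omega(n^3)$ triangles. Hence for some remaining $X$, the vertices $X_1$ and $X_2$ have $\Omega(n)$ common $G'$-neighbors in $V_3\sm\{X_3\}$. By the maximality of $X$, all of these are adjacent to $X_3$ in $G$, and together they lie in $\Omega(n^2)$ members of $\F$. Replace $\F$ by those members and repeat. After $t$ rounds the chosen vertices $X_3$ form a $K_t$, a contradiction.
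\end{proof}

To state what remains open, put
\[
f_t(k)=k-\limsup_{n\to\infty}\frac{\log m_t(n,k)}{\log n}.
\]
Theorem~\ref{thm:three} says that $f_3(k)=k^{1/2+o(1)}$. For $t\ge4$ our upper and lower bounds are different powers of $k$.

\begin{quest}\label{quest:main}
Does $f_t(k)=k^{1/(t-1)+o(1)}$ hold for every fixed $t\ge4$?
\end{quest}

Every $K_t$-free graph on $k$ vertices has an independent set of size $\Omega(k^{1/(t-1)})$, so Theorem~\ref{thm:transfer} cannot give a smaller exponent. Reaching this exponent through Theorem~\ref{thm:transfer} would require nearly optimal Ramsey graphs whose independence number is certified by a rational matrix. Recent explicit Ramsey graphs for larger cliques~\cite{IM} use ranks in positive characteristic, to which our proof of Theorem~\ref{thm:transfer} does not apply.

Finally, for triangle-free graphs Conjecture~\ref{conj:HNS} is true when $k=4$ and false when $k\ge13$.

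\begin{quest}
What is the least $k$ with $f_3(k)<k/2$?
\end{quest}

\end{document}
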